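# Large isoperimetric regions in homogeneous manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $X$ is a connected, non-compact, homogeneous Riemannian manifold of dimension $n\ge2$. It need not be simply connected. Write $|E|$ for volume, $P(E)$ for perimeter and $\nu$ for the outer unit normal, and put
$$I(v)=\inf_{|E|=v}P(E),\qquad \lambda=\mathrm{Ch}(X)=\inf_v \frac{I(v)}v,\qquad D(v)=I(v)-\lambda v .$$
For an isoperimetric region $\Omega$, let $r(\Omega)$ be its inradius and $h(\Omega)$ the **sum** of the principal curvatures of its boundary. Thus $h=(n-1)H$ in the usual normalization. The critical mean curvature $H(X)$ is the infimum of $\max|H|$ over closed immersed hypersurfaces. The constants $c,C$ and those implied by $\asymp$ depend only on $X$.

### Previous results

Meeks, Mira, Pérez and Ros [MMPR] proved the following when $n=3$ and $X$ is simply connected.

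* If $X\ne \mathbb S^2(\kappa)\times\mathbb R$ and $|\Omega|=v$, then $\partial\Omega$ is connected and $\lambda<\min\{h(\Omega),I(v)/v\}$.
* $\lambda=2H(X)=\lim_{v\to\infty} I(v)/v$.
* $h(\Omega)\to\lambda$ and $r(\Omega)\to\infty$ as $|\Omega|\to\infty$.

Their proof gives no rates. For $\lambda>0$ it uses a constant mean curvature foliation, constructed case by case from the classification of three-dimensional Lie groups.

In higher dimensions, $\lambda$ was computed for simply connected solvable groups by Peyerimhoff and Samiou [PS], and for connected amenable Lie groups by Polymerakis [Po]. These results leave out $\widetilde{\mathrm{SL}}(2,\mathbb R)$; see [MPT, §13]. Pittet [Pi] determined the order of growth of $I$, which does not determine the order of $D$ when $\lambda>0$. Hsiang [Hs] studied constant mean curvature hypersurfaces in non-compact symmetric spaces. Recent preprints treat the isoperimetric problem in $\mathrm{Nil}_3$ [EM] and in rank one symmetric spaces [Ka]. I know of no extension of the theorem of [MMPR] to general homogeneous manifolds.

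### New results

**Theorem A.** Let $\Omega\subset X$ be an isoperimetric region of volume $v$.

1. $I$ is concave. If $X$ has one end, then $I$ is strictly concave, $\partial\Omega$ is connected,
$$\lambda<h(\Omega)<I(v)/v,$$
and $h(\Omega')<h(\Omega)$ for every isoperimetric region $\Omega'$ of larger volume.
2. For $v\ge2$,
$$0\le h(\Omega)-\lambda\le \frac{D(v)}v\le \frac C{\log v}.$$
3. For large $v$, $r(\Omega)\ge c\log\big(v/D(v)\big)$. In particular $r(\Omega)\to\infty$ as $v\to\infty$.
4. The mean curvature vector $\mathbf H$ (the trace of the second fundamental form) of every closed immersed hypersurface satisfies $\|\mathbf H\|_\infty\ge\lambda$. The same holds for every non-zero compactly supported $(n-1)$-varifold. Consequently $\lambda=(n-1)H(X)$ for $n\le7$. This equality holds for all $n$ if varifolds are admitted in the definition of $H(X)$.

The rate in (2) is optimal, since $I(v)\asymp v/\log v$ in $\mathrm{Sol}_3$ [Pi].

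**Theorem B.** If $\lambda>0$, there is a smooth function $u$ on $X$, without critical points, such that
$$\operatorname{div}\frac{\nabla u}{|\nabla u|}=-\lambda .$$
The form $du$ is invariant under a cocompact group of isometries, which contains a one-parameter subgroup $a_t$ with $u\circ a_t=u+t$. Thus, in every dimension, $X$ is foliated by smooth congruent hypersurfaces with $h=\lambda$.

In dimension three we find the exact order of $D$. If $n=3$, $X$ is simply connected and $\lambda>0$, then $X$ is either $\widetilde{\mathrm{SL}}(2,\mathbb R)$ with a left-invariant metric, or $\mathbb R^2\rtimes_A\mathbb R$ with its canonical metric and $\lambda=\operatorname{tr}A$ [MMPR, §4].

**Theorem C.** For these spaces, $r(\Omega)\asymp\log v$ as $v=|\Omega|\to\infty$. Moreover:

1. In $\widetilde{\mathrm{SL}}(2,\mathbb R)$, $D(v)\asymp v^{1/3}$ and $h(\Omega)-\lambda\asymp v^{-2/3}$.
2. If $\det A\le0$, with eigenvalues $a_1>0\ge a_2$, then
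$$D(v)\asymp v^{\alpha},\qquad h(\Omega)-\lambda\asymp v^{\alpha-1},\qquad \alpha=\frac{a_1-a_2}{3a_1+a_2}\in[\tfrac13,1).$$
3. If $\det A>0$, then $D(v)\asymp\log v$ and $c/v\le h(\Omega)-\lambda\le C(\log v)/v$.

We also express $\lambda$, for every $X$, as a minimum over a compact quotient (Proposition 4.2). For $\widetilde{\mathrm{SL}}(2,\mathbb R)$ this is an explicit one-dimensional problem (Corollary 4.3).

Two points are left open. For $n\ge8$ and smooth competitors we prove only $(n-1)H(X)\ge\lambda$. In Theorem C(3), the bounds for $h-\lambda$ differ by a logarithm.

The main new step is in §5.2, where an anisotropic perturbation of the perimeter and a sliding argument show that a certain minimizer is everywhere positive. Several other steps adapt known ideas: second variation for concavity [BP], level sets of a periodic minimizer [BDG, CT], Korevaar's gradient estimate [Ko], calibration by a foliation [MMPR], and averaging over translations [CS].

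## 2. Standard facts

Fix a closed connected transitive group $G$ of isometries of $X$. It acts properly, and we identify its Lie algebra $\mathfrak g$ with a space of Killing fields. Balls of radius $R\ge1$ have volume at most $e^{CR}$. We use the following facts [Ma, Mo, MR, R].

**(F1)** Isoperimetric regions exist for all volumes and are bounded. Also $I(v)\asymp v^{(n-1)/n}$ as $v\to0$.

**(F2)** Call $E$ a *$\Lambda$-minimizer* if $P(E;B)\le P(E';B)+\Lambda|E\triangle E'|$ whenever $E\triangle E'\Subset B$ with $B$ bounded and open. Such a set has a canonical open representative, with the following properties.

* With constants depending on $\Lambda$, $|E\cap B(x,1)|\ge c$ for $x\in\overline E$, and $|B(x,1)\setminus E|\ge c$ for $x\notin E$. Also $P(E;B(x,s))\asymp s^{n-1}$ for $x\in\partial E$ and $s\le1$.
* $\partial E$ is $C^{1,\gamma}$ outside a closed singular set of dimension at most $n-8$, which is empty if $n\le7$. A boundary point touched by a smooth domain contained in $E$ is regular.
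* $\Lambda$-minimizers are compact in $L^1_{\rm loc}$. Along a convergent sequence the boundaries converge locally in Hausdorff distance, and in $C^{1,\gamma}$ near regular points of the limit.

**(F3)** If $E$ is isoperimetric, or locally minimizes $P-\lambda|\cdot|$, the regular part $\Sigma$ of $\partial E$ is smooth with constant mean curvature. For $Y\in\mathfrak g$, the function $w=\langle Y,\nu\rangle$ solves the Jacobi equation
$$\Delta w+(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu))w=0.$$
The singular set has zero capacity. That is, on any bounded region there are Lipschitz cutoffs $0\le\eta_j\le1$ which vanish near it, eventually equal $1$ on each compact subset of $\Sigma$, and satisfy $\int_\Sigma|\nabla\eta_j|^2\to0$.

## 3. Concavity: proof of Theorem A(1)

Let $\Omega$ be isoperimetric of volume $v$. The continuous function $g\mapsto|\Omega\cap g\Omega|$ on the connected group $G$ takes every value in $[0,v]$. The inequality
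$$P(\Omega\cap g\Omega)+P(\Omega\cup g\Omega)\le2P(\Omega)$$
therefore gives $I(v-s)+I(v+s)\le2I(v)$ for $0\le s\le v$. A midpoint concave function that is bounded below is concave, so $I$ is concave.

By first variation, $I(v+s)\le I(v)+h(\Omega)s+o(s)$. Hence $h(\Omega)$ is a supergradient of $I$ at $v$, and
$$\lambda\le h(\Omega)\le I(v)/v. \tag{3.1}$$

The functions $I$ and $D$ are concave and non-negative, hence non-decreasing, and both are positive by (F1). The ratios $I(v)/v$ and $D(v)/v$ are non-increasing. In particular $I(v)\le I(w)+I(1)|v-w|$ for $v\ge1$ and all $w$. So **isoperimetric regions of volume at least $1$ are $\Lambda$-minimizers with the uniform constant $\Lambda=I(1)$.**

The second variation of $P-h(\Omega)|\cdot|$ at $\Omega$ is
$$\mathcal S(\varphi)=\int_\Sigma|\nabla\varphi|^2-(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu))\varphi^2 .$$

**Lemma 3.1.** If $X$ has one end, each component $\Sigma_0$ of $\Sigma$ carries some $\varphi\in C_c^\infty(\Sigma_0)$ with $\mathcal S(\varphi)<0$.

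*Proof.* Suppose that $\mathcal S\ge0$ on $\Sigma_0$. For $w=\langle Y,\nu\rangle$, which is bounded, we have on $\Sigma_0$
$$\mathcal S(\eta_j|w|)=\mathcal S(\eta_jw)=\int w^2|\nabla\eta_j|^2\to0 .$$
By Cauchy–Schwarz for $\mathcal S$, the function $|w|$ is a weak solution of the Jacobi equation. By the strong maximum principle, $w$ vanishes either identically or nowhere on $\Sigma_0$.

Hence the fields of $\mathfrak g$ tangent to $\Sigma_0$ form a subalgebra of codimension one, and they span every tangent space of $\Sigma_0$. Let $G_1$ be the corresponding connected subgroup. Then $\Sigma_0$ is open in an orbit $G_1p$. Its frontier in the orbit consists of singular points, so it has zero $\mathcal H^{n-2}$-measure and cannot disconnect the orbit. Thus $\Sigma_0$ is dense in $G_1p$, and the orbit is bounded.

The closure of $G_1$ is therefore compact. It is not $G$, so by dimension it equals $G_1$. Now $G/G_1$ is a non-compact one-manifold with an invariant metric, that is, a line on which $G$ acts by translations. The compact stabilizer of $p$ acts trivially on this line. So $gp\mapsto gG_1$ is a proper surjection $X\to\mathbb R$, contradicting one-endedness. ∎

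Assume that $X$ has one end. If $\Sigma$ had two components, a combination of the two functions from the lemma would have mean zero and $\mathcal S<0$. This contradicts minimality, so $\Sigma$ and $\partial\Omega=\overline\Sigma$ are connected.

If $I$ were affine near $v$, its slope would be $h(\Omega)$. Then $\Omega$ would minimize $P-h(\Omega)|\cdot|$ among all sets of volume near $v$, contradicting the lemma. So $I$ is strictly concave, its supergradients strictly decrease, and both inequalities in (3.1) are strict. ∎

## 4. A formula for the Cheeger constant

### 4.1. A cocompact solvable subgroup

For a closed subgroup $Q\subset G$ with Lie algebra $\mathfrak q$, put $\chi(q)=|\det \mathrm{Ad}(q)|_{\mathfrak q}|$ and $\beta=d\log\chi\in\mathfrak q^*$.

**Lemma 4.1.** There is a closed cocompact subgroup $Q\cong Q_0\times\mathbb Z^k$, with $Q_0$ connected and solvable, having the following property. If $\chi\not\equiv1$, then for every $g\in G$ there is $Y\in\mathfrak q\cap\mathrm{Ad}(g)\mathfrak q$ with $\beta(Y)\ne0$.

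*Proof.* We use the Levi, Iwasawa and Bruhat decompositions [Kn]. Let $\bar G=\bar K\bar A\bar N$ be the quotient of $G$ by its radical. Its centre $Z\subset\bar K$ is discrete and finitely generated, and $\bar K/Z$ is compact. Let $Q_0$ be the preimage of $\bar A\bar N$.

A Levi subgroup $L$ covers $\bar G$, so $Z(L)$ maps onto $Z$. The linear semisimple group $\mathrm{Ad}_G(L)$ has finite centre, so $Z(L)\cap Z(G)$ has finite index in $Z(L)$. We can therefore choose a central subgroup $\Gamma\cong\mathbb Z^k$ of $G$ that maps injectively onto a finite-index subgroup of $Z$. Then $Q=Q_0\Gamma\cong Q_0\times\Gamma$ is closed and cocompact.

Let $\mathfrak a,\mathfrak n$ be the Lie algebras of $\bar A,\bar N$, and let $\tilde{\mathfrak a}\subset\mathfrak q$ be the preimage of $\mathfrak a$. Since $[\mathfrak a,\mathfrak n]=\mathfrak n$, we have $\mathfrak q=\tilde{\mathfrak a}+[\mathfrak q,\mathfrak q]$. The character $\chi$ is trivial on $\Gamma$. So if $\chi\not\equiv1$, then $\beta$ is non-zero on $\tilde{\mathfrak a}$.

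Write the image of $g$ as $\bar nwp$, where $\bar n\in\bar N$, $w$ normalizes $\mathfrak a$, and $p$ normalizes $\mathfrak a+\mathfrak n$. Lift $\bar n$ to $q\in Q$. Then $\mathrm{Ad}(q)\tilde{\mathfrak a}\subset\mathfrak q\cap\mathrm{Ad}(g)\mathfrak q$, and $\beta\circ\mathrm{Ad}(q)=\beta$. ∎

Fix this $Q$, a left Haar measure $dq$, and a compact set $K_0\subset X$ with $QK_0=X$. Call a function or measure $\mu$ on $X$ *equivariant* if $q^*\mu=\chi(q)\mu$ for all $q\in Q$. For a compactly supported function or measure $\sigma$, and for $k\in C_c(X)$, set
$$\mathcal A\sigma=\int_Qq^*\sigma\,dq,\qquad \mathcal Tk(x)=\int_Qk(q^{-1}x)\,dq .$$
Then $\mathcal A\sigma$ is equivariant and $\mathcal Tk$ is invariant.

Choose $0\le k_0\in C_c^\infty(X)$ with $\mathcal Tk_0=1$, and define $\oint\mu=\int k_0\,d\mu$ for equivariant $\mu$. Inversion carries $dq$ to $\chi\,dq$, so $\mathcal A(k\mu)=(\mathcal Tk)\mu$. By Fubini,
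$$\oint\mathcal A\sigma=\sigma(X),\qquad \int k\,d\mu=\oint(\mathcal Tk)\mu. \tag{4.1}$$

Tessera [T] proved that a connected amenable Lie group with compact generating set $S$ has compact sets $W_j\subset S^j$ of positive left Haar measure with
$$|sW_j\triangle W_j|\le C|W_j|/j\qquad(s\in S).$$
Taking products with cubes in $\mathbb Z^k$ gives such sets in $Q$. After changing $C$, the estimate holds for $s$ in any fixed compact set.

Define $k_j(x)=|W_j|^{-1}\int_Q k_0(q^{-1}x)1_{W_j}(q^{-1})\,dq$. For $p\in Q$,
$$k_j(p^{-1}x)=|W_j|^{-1}\int_Qk_0(s^{-1}x)\,1_{sW_j}(p)\,ds .$$
Since $\mathcal Tk_0=1$, the gradient in $x$ is unchanged if $1_{sW_j}$ is replaced by $1_{sW_j}-1_{W_j}$. For $x\in K_0$, only a fixed compact set of elements $s$ contributes. Integrating in $p$ gives the first two of the following properties, and $W_j\subset S^j$ gives the third:
$$\mathcal Tk_j=1,\qquad \mathcal T|\nabla k_j|\le C/j,\qquad |\operatorname{spt}k_j|\le e^{Cj}. \tag{4.2}$$

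### 4.2. The formula and the rate

**Proposition 4.2.** We have
$$\lambda=\min\Big\{\oint|Df| \;:\; 0\le f\in BV_{\rm loc}(X)\text{ equivariant},\ \oint f=1\Big\}.$$

*Proof, together with that of Theorem A(2).* Call the infimum $\lambda_0$. By (4.1), a minimizing sequence is bounded in $BV$ on compact sets, so a minimizer $f$ exists. For a bounded set $E$ we have $|D\mathcal A1_E|\le\mathcal A|D1_E|$. Hence $\lambda_0|E|\le P(E)$ by (4.1), and $\lambda_0\le\lambda$.

Conversely, (4.1) and (4.2) give
$$\int k_jf=1,\qquad \int|D(k_jf)|\le\lambda_0+C/j .$$
By the coarea formula, some superlevel set $E$ of $k_jf$ has $P(E)/|E|\le\lambda_0+C/j$ and $|E|\le e^{Cj}$. Thus $\lambda=\lambda_0$. Since $I(v)/v$ is non-increasing, we also get $D(v)/v\le C/j$ for $v\ge e^{Cj}$. With (3.1), this proves Theorem A(2). ∎

By [Mi], every left-invariant metric on $\widetilde{\mathrm{SL}}(2,\mathbb R)$ has a left-invariant orthonormal frame with
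$$[e_1,e_2]=\tfrac{ab}{d}e_3,\quad [e_2,e_3]=-\tfrac{bd}{a}e_1,\quad [e_3,e_1]=-\tfrac{ad}{b}e_2\qquad(a,b,d>0).$$

**Corollary 4.3.** For this metric, with $\mathbf w(\theta)=(a\cos\theta,b\sin\theta,d)$,
$$\lambda=\min_{m}\frac{\int_0^{2\pi}|(m\mathbf w)'|\,d\theta}{\int_0^{2\pi}m\,d\theta},$$
where $m$ ranges over smooth positive $2\pi$-periodic functions. In particular,
$$\sqrt{ab}\le\lambda\le\frac1{2\pi}\int_0^{2\pi}\sqrt{a^2\sin^2\theta+b^2\cos^2\theta}\,d\theta .$$

*Proof.* Take $G=X$. The fields $w_i\partial_\theta$ have the same brackets as the $e_i$, and generate the standard right action of $G$ on the circle. We may take $Q=Q_0\times Z(G)$ to be the stabilizer of $0$. Equivariant functions then have the form $f(s\exp(\theta e_3/d))=\chi(s)m(\theta)$ with $s\in Q_0$.

The functional $\oint$ is invariant under right translations, by (4.1), the identity $f=\mathcal A(k_0f)$ and the unimodularity of $G$. So $\oint f$ is a fixed multiple of $\int m\,d\theta$, and $\oint e_if=0$. The function $e_if$ corresponds to $w_im'+b_im$ for some function $b_i$ independent of $m$. Its integral vanishes for all $m$, so $b_i=w_i'$. The formula follows from Proposition 4.2, since §5 shows that the minimizer is smooth and positive.

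The upper bound is the case $m=1$. The plane curve $m(\theta)(a\cos\theta,b\sin\theta)$ encloses area $\frac{ab}2\int m^2\ge\frac{ab}{4\pi}(\int m)^2$. The planar isoperimetric inequality gives the lower bound. ∎

## 5. The foliation: proof of Theorem B

Assume $\lambda>0$, and let $f$ be a minimizer in Proposition 4.2. We have $\chi\not\equiv1$, since otherwise a constant would be admissible.

### 5.1. Superlevel sets are local minimizers

Let $\psi\in BV(X)$ have compact support, and put $\sigma=|D(f+\psi)|-|Df|$. There is a compact set $W\subset Q$ such that, near $\operatorname{spt}k_0$,
$$f+t\mathcal A\psi=\Big(1-t\int_W\chi\,dq\Big)f+t\int_W(f+\psi)\circ q\,dq .$$
For small $t>0$, the triangle inequality gives $|D(f+t\mathcal A\psi)|\le|Df|+t\mathcal A\sigma$ there. Applying Proposition 4.2 to $|f+t\mathcal A\psi|$, we obtain
$$\lambda\Big(1+t\int\psi\Big)\le\oint|D(f+t\mathcal A\psi)|\le\lambda+t\,\sigma(X).$$
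So $f$ minimizes $\int|Df|-\lambda\int f$ under compactly supported perturbations.

We now use the truncation argument of [BDG]. Suppose $f=f_1+f_2$, where both terms are non-decreasing Lipschitz functions of $f$. Then $|Df|=|Df_1|+|Df_2|$, so $f_1$ is a local minimizer too. Hence $\min\{(f-s)_+/\varepsilon,1\}$ is a local minimizer, and so is its limit as $\varepsilon\to0$.

Thus, for every $s\ge0$, the set $E_s=\{f>s\}$ locally minimizes $P-\lambda|\cdot|$. We take the open representatives from (F2). They satisfy $qE_s=E_{\chi(q)s}$.

### 5.2. The minimizer is positive

We claim that the non-empty $Q$-invariant set $U=E_0$ is all of $X$. Suppose it is not.

*Step 1: a smaller anisotropic perimeter.* Let $\mathcal C\subset TX$ consist of the vectors orthogonal to all the fields in some conjugate $\mathrm{Ad}(g)\mathfrak q$. This is a $G$-invariant cone, and it is closed because $G/Q$ is compact. At regular points of $\partial U$ the normal lies in $\mathcal C$.

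On the other hand, the absolutely continuous part $\nabla f$ of $Df$ satisfies $\langle\nabla f,Y\rangle=\beta(Y)f$ for $Y\in\mathfrak q$. By Lemma 4.1, $\nabla f\notin\mathcal C$ almost everywhere in $U$.

We can therefore choose a $G$-invariant, even, one-homogeneous function $b\ge0$ on $TX$, smooth off the zero section, which vanishes near the non-zero vectors of $\mathcal C$ and has $\oint b(\nabla f)>0$. For small $\delta>0$, the function $\Phi(w)=|w|-\delta b(w)$ is a norm on each tangent space, and $\oint\Phi(Df)<\lambda$. Put $P_\Phi(E)=\int_{\partial^*E}\Phi(\nu)$.

Fix $\lambda'$ with $\oint\Phi(Df)<\lambda'<\lambda$. By (4.1) and (4.2), $\int\Phi(D(k_jf))<\lambda'\int k_jf$ for large $j$. The coarea formula gives a bounded set $S\subset U$ with
$$P_\Phi(S)<\lambda'|S| .$$
The singular set of $\partial U$ is $\mathcal H^{n-1}$-null. After removing from $S$ finitely many balls of small total perimeter and volume, we may assume that $\overline S$ misses it.

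Let $M$ minimize $P_\Phi-\lambda'|\cdot|$ among subsets of $S$. Then $|M|>0$, and
$$P_\Phi(M)-P_\Phi(M\setminus M')\le\lambda'|M'|\qquad\text{for all }M'\subset M. \tag{5.1}$$
Property (5.1) is preserved by $G$. Let $K\subset\overline U$ be the essential support of $1_M$, a compact set.

*Step 2: sliding.* We show that some translate of $K$ lies in $\overline U$ and contains a regular point $p$ of $\partial U$. This is clear if $K$ meets $\partial U$.

Otherwise, $O=\{g:gK\subset U\}$ is a non-empty proper open subset of the connected group $G$. Choose a small smooth open ball $\mathcal B\subset O$ with a boundary point $g_0\notin O$. Then $g_0K\subset\overline U$, and $p=g_0x\in\partial U$ for some $x\in K$. The map $g\mapsto gx$ is a submersion. Restricting it to a local section through $g_0$ transverse to $\partial\mathcal B$ shows that $\mathcal Bx\subset U$ contains a smooth domain with $p$ on its boundary. By (F2), $p$ is regular. Replace $M$ and $K$ by their translates under $g_0$.

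*Step 3: comparison at $p$.* Let $\rho$ be the signed distance to $\partial U$, negative in $U$. Near $p$, put
$$\omega=\rho-\operatorname{dist}(\cdot,p)^4,\qquad Z=\nabla\omega/|\nabla\omega| .$$
Then $Z(p)\in\mathcal C$ and $\operatorname{div}Z(p)=\lambda$. On a small ball $B$ about $p$, we have $\operatorname{div}Z>\lambda'$, and $\Phi$ agrees with $|\cdot|$ near $Z$. By convexity, $\langle Z,w\rangle\le\Phi(w)$ for all $w$, and $\Phi(Z)=1$.

On $K\cap B$ we have $\omega\le-\operatorname{dist}(\cdot,p)^4$. So for small $s>0$, the set $M'=M\cap B\cap\{\omega>-s\}$ has positive volume and is compactly contained in $B$. For almost every such $s$, the divergence theorem gives
$$\lambda'|M'|<\int_{M'}\operatorname{div}Z\le P_\Phi(M)-P_\Phi(M\setminus M').$$
This contradicts (5.1). Hence $f>0$ almost everywhere.

### 5.3. Smoothness

Choose $Y\in\mathfrak q$ with $\beta(Y)=1$. Put $a_t=\exp(tY)$, $Q_1=\ker\chi$ and $E=E_1$. Let $\Sigma$ be the regular part of $\partial E$.

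Since $0<f<\infty$ almost everywhere, $E_s\to X$ as $s\to0$ and $E_s\to\emptyset$ as $s\to\infty$, in $L^1_{\rm loc}$. By the density estimates, a given compact set lies in $E_s$ for small $s$ and misses $\overline{E_s}$ for large $s$. This has two consequences.

* Each orbit $a_tx$ lies in $E$ for $t\gg0$ and outside $\overline E$ for $t\ll0$.
* If $qx\in\partial E$ with $x\in K_0$, then $|\log\chi(q)|\le C$. Hence $\partial E\subset Q_1K_1$ for some compact set $K_1$.

The Jacobi function $J=-\langle Y,\nu\rangle$ on $\Sigma$ is non-negative, because $a_tE\subset E$ for $t>0$. It is $Q_1$-invariant, because $\mathrm{Ad}(q)Y-Y$ lies in $\ker\beta$ and so is tangent to $\Sigma$. We claim that $\inf_\Sigma J>0$.

The smooth function $z=\log\mathcal Ak_0$ satisfies $z\circ q=z+\log\chi(q)$. So $Yz=1$, the tensors $\nabla z$ and $\nabla^2z$ are bounded, and $z$ and $\Delta_\Sigma z$ are bounded on $\Sigma$. Use the identity
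$$1=\langle\nabla^\Sigma z,Y\rangle-J\langle\nabla z,\nu\rangle$$
on $\Sigma\cap K_1$, and then $Q_1$-invariance. This gives $j_0,c>0$ such that $|\nabla^\Sigma z|\ge c$ wherever $J\le j_0$.

By (F2), $P(E;B(o,R))\le Ce^{LR}$ for some $L$, where $o$ is a fixed point. Fix $\kappa>\max\{L^2,\sup|\mathrm{Ric}|\}$, so that $\Delta_\Sigma J\le\kappa J$. For large $k$, we have $\Delta_\Sigma e^{kz}\ge\kappa e^{kz}$ on $\{J\le j_0\}$. Choose $\delta>0$ with $\delta e^{kz}\le j_0$ on $\Sigma$.

The bounded function $\zeta=(\delta e^{kz}-J)_+$ then satisfies $\Delta_\Sigma\zeta\ge\kappa\zeta$ where it is positive. Testing with $\zeta\eta^2$ yields
$$\kappa\int_\Sigma\zeta^2\eta^2\le\int_\Sigma\zeta^2|\nabla\eta|^2$$
for Lipschitz $\eta$ with compact support in $\Sigma$. By (F3) and the area growth bound, this extends to $\eta=e^{-L\operatorname{dist}(o,\cdot)}$. Since $\kappa>L^2$, we get $\zeta=0$, which proves the claim.

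In local coordinates in which $Y=\partial_n$, the inner normal of $E$ therefore lies almost everywhere in a fixed acute cone about $\partial_n$. So $\partial E$ is locally a Lipschitz graph. The graph solves the constant mean curvature equation weakly, and is smooth by De Giorgi–Nash and Schauder theory.

Each orbit of $a_t$ crosses $\partial E$, always transversally and inwards, hence exactly once. So $(t,x)\mapsto a_tx$ is a diffeomorphism $\mathbb R\times\partial E\to X$. Define $u(a_tx)=t$ for $x\in\partial E$. Then $\{u>t\}=E_{e^t}$, so $f=e^u$ almost everywhere and $u\circ q=u+\log\chi(q)$. The outer normal of $\{u>t\}$ is $-\nabla u/|\nabla u|$, and its boundary has $h=\lambda$. ∎

## 6. Proof of Theorem A(3) and A(4)

When $\lambda>0$, put $N=\nabla u/|\nabla u|$. By cocompactness, $|\nabla u|\asymp1$ and $|\nabla N|\le C$. For a bounded set $E$ of finite perimeter, the divergence theorem gives
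$$F(E):=P(E)-\lambda|E|=\int_{\partial^*E}\big(1+\langle N,\nu\rangle\big)=\frac12\int_{\partial^*E}|N+\nu|^2. \tag{6.1}$$

### Proof of A(4)

The lower bound is trivial if $\lambda=0$, so let $\lambda>0$. For a hyperplane $\Pi$ with unit normal $\mathbf n$, let $s$ be the length of the projection of $N$ to $\Pi$. Since $\nabla_{\mathbf n}N\perp N$,
$$\operatorname{div}_\Pi N=-\lambda-\langle\nabla_{\mathbf n}N,\mathbf n\rangle\le-\lambda+Cs .$$
Hence, for $k>0$,
$$\operatorname{div}_\Pi(e^{-ku}N)\le e^{-ku}(-\lambda+Cs-cks^2)\le e^{-ku}(-\lambda+C'/k).$$
The first variation formula gives $\|\mathbf H\|_\infty\ge\lambda-C'/k$. Let $k\to\infty$.

By A(2), boundaries of large isoperimetric regions approach this bound, whether or not $\lambda>0$. They are smooth if $n\le7$. ∎

### Proof of A(3)

Put $\varepsilon=D(v)/v$, which tends to $0$ by A(2).

Suppose first that $\lambda=0$. By (F2), a maximal $2$-separated subset of $\partial\Omega$ has at most $CP(\Omega)$ points. The balls of radius $r(\Omega)+3$ about these points cover $\Omega$. So $v\le Ce^{Cr(\Omega)}D(v)$, as required.

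Now let $\lambda>0$, and let $\mu$ be the measure $\frac12|N+\nu|^2\,d\mathcal H^{n-1}$ on $\partial\Omega$. Its total mass is $\varepsilon v$.

**Lemma 6.1.** If $v\ge1$, $y\in\partial\Omega$ and $\mu(B(y,1))\le1/C$, then $y$ is regular and
$$|N+\nu|^{n+1}(y)\le C\mu(B(y,1)).$$

*Proof.* Consider any sequence $(\Omega_j,y_j)$ with $\mu_j(B(y_j,1))\to0$. After translating by $Q$ and passing to a subsequence, $\Omega_j\to\Omega_\infty$ and $y_j\to y_\infty\in\partial\Omega_\infty$. By lower semicontinuity, $\nu=-N$ almost everywhere on $\partial^*\Omega_\infty$ near $y_\infty$. In a foliated chart, $1_{\Omega_\infty}$ is therefore a non-decreasing function of $u$ alone. So $\Omega_\infty=\{u>u(y_\infty)\}$ near $y_\infty$.

By (F2), the bound $0\le h(\Omega_j)\le I(1)$ and Schauder estimates, the $\partial\Omega_j$ are eventually graphs with uniform $C^2$ bounds near $y_j$.

Consequently, when $\mu(B(y,1))$ is small enough, $N+\nu$ is uniformly Lipschitz on a disc of uniform size about $y$ in $\partial\Omega$. If $s=|N+\nu|(y)$, then $|N+\nu|\ge s/2$ on a disc of radius $cs$. The estimate follows. ∎

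Let $L=1+\sup|\nabla u|$, $R\ge1$ and $x\in K_0$. For $y\in B(x,R)$, let $\gamma:[0,R]\to X$ be a geodesic from $x$ to $y$ of speed at most $1$. Put $\tilde\gamma(s)=a_{Ls}\gamma(s)$. Then $(u\circ\tilde\gamma)'\ge1$. Killing fields grow at most exponentially, since they are Jacobi fields along geodesics. Hence
$$\langle\tilde\gamma',N\rangle\ge c,\qquad|\tilde\gamma'|\le e^{CR},\qquad\tilde\gamma\subset B(x,C_1R).$$
The last inclusion uses $\operatorname{dist}(a_tx,x)\le t|Y(x)|$ for $t\geq 0$.

By Fubini, the upper density bound and $P(\Omega)\ge\lambda v$, some $x\in\partial\Omega$ satisfies
$$\mu(B(x,C_1R+1))\le e^{CR}\varepsilon .$$
Translate by $Q$ so that $x\in K_0$. Take $R=c_1\log(1/\varepsilon)$ with $c_1$ small and $v$ large. By Lemma 6.1, every point where $\tilde\gamma$ meets $\partial\Omega$ is regular, and there
$$\langle\tilde\gamma',\nu\rangle\le-c+e^{CR}\varepsilon^{1/(n+1)}<0 .$$
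So $\tilde\gamma$ enters $\Omega$ at once and never leaves it. The endpoints of these paths fill the ball $a_{LR}B(x,R)$, and therefore $r(\Omega)\ge R$. ∎

## 7. Dimension three: proof of Theorem C

### 7.1. Reductions

Suppose that $D(v)\asymp v^\alpha$ with $\alpha>0$. Since $h(\Omega)-\lambda$ is a supergradient of $D$,
$$\frac{D(Lv)-D(v)}{(L-1)v}\le h(\Omega)-\lambda\le\frac{D(v)}v .$$
A large fixed $L$ gives $h(\Omega)-\lambda\asymp v^{\alpha-1}$.

The asserted bounds on $D$, together with A(3), give $r(\Omega)\ge c\log v$. The reverse bound holds because $\lambda>0$ forces $|B(x,R)|\ge ce^{\lambda R}$ for $R\ge1$. It remains to estimate $D$, and to prove $h-\lambda\ge c/v$ when $\det A>0$.

The group $\mathbb R^2\rtimes_A\mathbb R$ has the product $(\mathbf x,z)(\mathbf x',z')=(\mathbf x+e^{zA}\mathbf x',z+z')$. Its orthonormal left-invariant frame consists of the columns $e_1,e_2$ of $e^{zA}$ and $e_3=\partial_z$. We can take $u=z$ in (6.1), so that $F(E)=\int_{\partial E}(1+\nu_3)$.

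Suppose a bi-Lipschitz diffeomorphism between two of our spaces carries one function $u$ to a positive multiple of the other. It acts in a uniformly bi-Lipschitz way on unit conormals. By (6.1), it changes $F$, as well as volume, by bounded factors. Since $D(v)\le D(Lv)\le LD(v)$ for $L\ge1$, the two functions $D$ are comparable.

Lie group isomorphisms are bi-Lipschitz. We may therefore conjugate $A$ and multiply it by a positive constant.

For $\widetilde{\mathrm{SL}}(2,\mathbb R)$, use the coordinates $(s,\theta)$ of Corollary 4.3, with $s=(x,z)\in Q_0=\mathbb R\rtimes\mathbb R$ and $\chi(s)=e^z$. Then $u=z+\log m(\theta)$. The map $(x,z,\theta)\mapsto(x,\theta,u)$ is a diffeomorphism onto the space with $A=\operatorname{diag}(1,0)$, which is $\mathbb H^2\times\mathbb R$. It intertwines cocompact isometric actions of $Q_0\times\mathbb Z$, so it is bi-Lipschitz. Thus (1) follows from (2).

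For the upper bounds we use the following observation. On a boundary piece where $V=-\nu_3/\sqrt{\nu_1^2+\nu_2^2}$ is positive and finite,
$$(1+\nu_3)\,d\mathcal H^2=\big(\sqrt{1+V^2}-V\big)\,d\ell\,dz\le\frac{d\ell\,dz}{2V}. \tag{7.1}$$
Here $d\ell$ is length in the horizontal slices. A horizontal bottom face contributes nothing to $F$, and a horizontal top face contributes twice its area.

### 7.2. The case $\det A>0$

The eigenvalues of $A$ have positive real part. After conjugation, $\langle Aw,w\rangle\ge\kappa|w|^2$ for some $\kappa>0$. Put $\rho(z)=e^{\kappa(T-z)/2}$ and
$$E=\{0<z<T,\ |e^{-zA}\mathbf x|<\rho(z)\}.$$
Then $|E|=\pi(e^{\kappa T}-1)/\kappa$. On the lateral boundary, $V\ge\rho'+\kappa\rho=\kappa\rho/2$. By (7.1), $F(E)\le2\pi T/\kappa+2\pi$. Hence $D(v)\le C\log v$.

For the lower bound, return to the original $A$. We derive a Minkowski formula from dilations, as is done for $\mathrm{Nil}_3$ in [EM]. The automorphism $(\mathbf x,z)\mapsto(e^t\mathbf x,z)$ multiplies volume by $e^{2t}$, and it multiplies the area element by $\big(e^{2t}(1-\nu_3^2)+e^{4t}\nu_3^2\big)^{1/2}$. First variation gives $\int_{\partial\Omega}(1+\nu_3^2)=2h(\Omega)v$. Since $\int_{\partial\Omega}\nu_3=-\lambda v$, we obtain
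$$2\big(h(\Omega)-\lambda\big)v=\int_{\partial\Omega}(1+\nu_3)^2 .$$

At a highest point of $\Omega$ we have $\nu_3=1$. For $v\ge1$ the second fundamental form is uniformly bounded [MMPR, §2.1], so the right side is at least $c$. Thus $h(\Omega)-\lambda\ge c/v$. Since $D'=h-\lambda$ almost everywhere, $D(v)\ge c\log v$.

### 7.3. The case $\det A\le0$

We may take $A=\operatorname{diag}(1,-\sigma)$ with $\sigma=-a_2/a_1\in[0,1)$. Then $\lambda=1-\sigma$ and $\alpha=(2-\lambda)/(2+\lambda)$. The metric is
$$e^{-2z}dx^2+e^{2\sigma z}dy^2+dz^2 .$$

*Upper bound.* For $T\ge1$, take $E=\{0<z<T,\ |x|<p(z),\ |y|<q(z)\}$, where
$$p(z)=e^T+e^{(T+z)/2},\qquad q(z)=e^{\lambda T/2}(2-e^{-z/2}).$$
Then $|E|\asymp e^{(1+\lambda/2)T}$. On the two pairs of lateral faces, $V=e^{-z}p'$ and $V=e^{\sigma z}q'$ respectively. By (7.1),
$$F(E)\le 8p(T)q(T)e^{-\lambda T}+2\int_0^T\Big(\frac{q\,e^{(1+\sigma)z}}{p'}+\frac{p\,e^{-(1+\sigma)z}}{q'}\Big)dz\le Ce^{(1-\lambda/2)T}.$$
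Hence $D(v)\le Cv^\alpha$.

*Lower bound.* Let $\Omega$ be isoperimetric of large volume $v$, and put $\varepsilon=D(v)/v$. We have $\nu_2^2\le2(1+\nu_3)$ and $P(\Omega)\le2v$. For $\xi\in[0,1]$, the inequality $\nu_3+\xi\nu_1>0$ forces $\nu_3\ge-1/\sqrt2$. Therefore
$$\int_{\partial\Omega}|\nu_2|\le2\sqrt\varepsilon\,v,\qquad(\nu_3+\xi\nu_1)_+\le5(1+\nu_3). \tag{7.2}$$

Let $\gamma$ be a piecewise smooth path from the identity to $g$, with left-invariant velocity $W(t)$. If $p\in\Omega$ and $pg\notin\Omega$, then $p\gamma(t)$ exits $\Omega$ at a point where $\langle W(t),\nu\rangle\ge0$. Right translation by $\gamma(t)^{-1}$ multiplies volume by $e^{\lambda z(\gamma(t))}$. The area formula for $(t,x)\mapsto x\gamma(t)^{-1}$, with $x\in\partial\Omega$, thus gives
$$|\{p\in\Omega:pg\notin\Omega\}|\le\int e^{\lambda z(\gamma(t))}\int_{\partial\Omega}\langle W(t),\nu\rangle_+\,dt. \tag{7.3}$$

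Define $\ell=c_0\varepsilon^{-1/2}$ and $e^{\lambda T}=c_0/\varepsilon$, where $c_0>0$ is a small constant. For $(\xi,\eta)\in[0,1]\times[0,\ell]$, put
$$g(\xi,\eta,t)=\exp(\eta e_2)\exp(Te_3)\exp\big(t(e_3+\xi e_1)\big)=\big(\xi e^T(e^t-1),\ \eta,\ T+t\big).$$
Apply (7.3) along these three segments. By (7.2), if $c_0$ is small,
$$|\{p\in\Omega:p\,g(\xi,\eta,1)\notin\Omega\}|\le\big(2\ell\sqrt\varepsilon+Ce^{\lambda T}\varepsilon\big)v\le v/2 .$$
By Fubini, there is $p\in\Omega$ such that $p\,g(\xi,\eta,1)\in\Omega$ for a set of parameters $(\xi,\eta)$ of measure at least $\ell/2$.

For $t\ge1$, the map $(\xi,\eta,t)\mapsto p\,g(\xi,\eta,t)$ is injective, with Riemannian Jacobian
$$e^T(e^t-1)e^{-\lambda(T+t)}\ge\tfrac12e^{\sigma T}.$$
Each of the selected $t$-curves leaves the bounded set $\Omega$, and has velocity $e_3+\xi e_1$. Apply the area formula to the projection of the exit points onto the $(\xi,\eta)$-plane. With (7.2), this gives
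$$\tfrac12e^{\sigma T}\cdot\tfrac\ell2\le5\int_{\partial\Omega}(1+\nu_3)=5D(v).$$
Since $\frac12+\frac\sigma\lambda=\frac{2-\lambda}{2\lambda}$, this says that
$$D(v)\ge c\,\big(v/D(v)\big)^{(2-\lambda)/(2\lambda)} .$$
Equivalently, $D(v)\ge cv^{\alpha}$. This completes the proof of Theorem C. ∎

## References

[BP] C. Bavard, P. Pansu, *Sur le volume minimal de $\mathbf R^2$*, Ann. Sci. École Norm. Sup. 19 (1986).

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[CT] A. Chambolle, G. Thouroude, *Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem*, Netw. Heterog. Media 4 (2009).

[CS] T. Coulhon, L. Saloff-Coste, *Isopérimétrie pour les groupes et les variétés*, Rev. Mat. Iberoamericana 9 (1993).

[EM] J. M. Espinar, P. Mira, *The isoperimetric problem in the Riemannian Heisenberg 3-space*, arXiv:2611.08309.

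[Hs] W.-Y. Hsiang, *On soap bubbles and isoperimetric regions in non-compact symmetric spaces, I*, Tôhoku Math. J. 44 (1992).

[Ka] D. Kalaj, *The Gromov–Ros conjecture for rank-one symmetric spaces of noncompact type*, arXiv:2607.20055.

[Kn] A. Knapp, *Lie Groups Beyond an Introduction*, 2nd ed., Birkhäuser, 2002.

[Ko] N. Korevaar, *An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation*, Proc. Sympos. Pure Math. 45 (1986).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[MMPR] W. H. Meeks III, P. Mira, J. Pérez, A. Ros, *Isoperimetric domains of large volume in homogeneous three-manifolds*, Adv. Math. 264 (2014); arXiv:1303.4222.

[MPT] W. H. Meeks III, J. Pérez, G. Tinaglia, *Constant mean curvature surfaces*, arXiv:1605.02512.

[Mi] J. Milnor, *Curvatures of left invariant metrics on Lie groups*, Adv. Math. 21 (1976).

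[Mo] F. Morgan, *Regularity of isoperimetric hypersurfaces in Riemannian manifolds*, Trans. Amer. Math. Soc. 355 (2003).

[MR] F. Morgan, M. Ritoré, *Isoperimetric regions in cones*, Trans. Amer. Math. Soc. 354 (2002).

[PS] N. Peyerimhoff, E. Samiou, *The Cheeger constant of simply connected, solvable Lie groups*, Proc. Amer. Math. Soc. 132 (2004).

[Pi] C. Pittet, *The isoperimetry of homogeneous Riemannian manifolds*, J. Differential Geom. 54 (2000).

[Po] P. Polymerakis, *Spectral estimates for Riemannian submersions with fibers of basic mean curvature*, arXiv:2003.09843.

[R] M. Ritoré, *Isoperimetric Inequalities in Riemannian Manifolds*, Birkhäuser, 2023.

[T] R. Tessera, *Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces*, Comment. Math. Helv. 86 (2011); arXiv:math/0603138, §1.2.
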